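\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\pf}{{\em Proof}: }
\newcommand{\qed}{\hfill $\blacksquare$\medskip}

\begin{document}

\centerline{\Large\bf Petrie's Conjecture for Torus Actions of Rank Two}
\vskip 10mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that a closed smooth manifold with the integral cohomology ring of $\CP^n$ has standard Pontryagin classes if it admits an effective smooth action of a two-dimensional torus. There is no restriction on $n$ or on the fixed point set. The proof combines a vanishing theorem for equivariant Spin$^c$ indices with a minimal distance argument in the plane of weights, and it also determines the equivariant Pontryagin classes.

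\setcounter{section}{-1}
\section{\normalsize Introduction}

In [{\bf AH}], Atiyah and Hirzebruch compared the two expansions of the fixed point formula for a circle action, and concluded that the equivariant index of the Dirac operator is zero. One line of work that grew out of their argument concerns Witten's operators [{\bf W}]. Their rigidity was proved by Taubes [{\bf T}], Bott-Taubes [{\bf BT}] and Liu [{\bf Liu}], and was refined to families on the $K$-theory level by Liu, Ma and Zhang [{\bf LiuMaZ}]. Behind all these theorems lies the question of how far a continuous symmetry determines the characteristic classes of a manifold.

Petrie [{\bf P1}] put this question in a sharp form. For each $n\geq 3$ there are infinitely many smooth manifolds homotopy equivalent to $\CP^n$ with distinct Pontryagin classes [{\bf Hs}]. He conjectured that if such a manifold $M$ carries a nontrivial smooth circle action, then
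\begin{equation}\label{petrie}
p(M)=(1+x^2)^{n+1},
\end{equation}
where $x$ generates $H^2(M,\bZ)$.

The conjecture is known for $n\leq 4$ by Dejter [{\bf Dj}] and James [{\bf J}], and for at most four fixed components by Wang [{\bf Wa}], Yoshida [{\bf Y}], Tsukada-Washiyama [{\bf TW}] and Masuda [{\bf M}]. Hattori [{\bf H}] proved it when there is an invariant stable almost complex structure with standard first Chern class. Dessai [{\bf De}] used elliptic genera to treat $n<12$ for certain Pin$(2)$-actions with a fixed point.

For an effective action of a torus of rank $r$, Petrie [{\bf P3}] obtained (\ref{petrie}) when $r=n$. Dessai and Wilking [{\bf DW}] reached the range $n<4r-1$, by showing that the tangential representations are then those of a linear action. Their bound is optimal for this property, which already fails for Petrie's exotic actions on $\CP^3$ [{\bf P2}]. To go further, one has to compute the Pontryagin classes in the presence of exotic representations.

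In the present paper we prove (\ref{petrie}) for $r=2$, and hence for all $r\geq 2$, in every dimension. More precisely, we show that the difference between the tangential representation of $M$ and that of the linear model is the same at all fixed components. We also show that the equivariant indices of the Spin$^c$ Dirac operators on $M$ are those of the linear model, multiplied by one fixed virtual character. As a consequence, a homotopy $\CP^n$ with nonstandard Pontryagin classes has no compact group of symmetries of dimension greater than three. We do not prove the conjecture for circle actions; that case remains open.

The proof has two parts. First, we assemble the Spin$^c$ indices into a Laurent polynomial $\Psi$, which interpolates the functions attached to the fixed components in [{\bf P1}]. As in [{\bf AH}], [{\bf H}] and [{\bf LiuMaZ}, \S 1], we expand the fixed point contributions in different directions and compare the results weight by weight. In rank two these directions can be joined by paths. This gives more vanishing than for a circle, and it controls the Newton polytope of $\Psi$. The connectedness argument is modeled on Demazure's computation of the cohomology of toric line bundles [{\bf D}].

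Second, we regard the weights of the Hopf bundle at the fixed components as a finite set in the plane. We choose two parallel lines which carry different data and are as close as possible. The idea comes from Kelly's proof of the Sylvester-Gallai theorem [{\bf C}]. Minimality makes the short weights on the two lines agree, and it restricts the relative position of their points. These two facts turn out to be contradictory.

The paper is arranged as follows. Section 1 contains the vanishing theorem and the facts on weights that we need. In Section 2 we state the main results and deduce them from two intermediate results, whose proofs occupy Sections 3 and 4.

\section{\normalsize Spin$^c$ indices on a cohomology projective space}

In this section we construct $\Psi$. Section 1.1 describes the fixed point data. The vanishing theorem is stated in Section 1.2 and proved in Section 1.3. Sections 1.4 and 1.5 deal with the fixed manifolds of subcircles.

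Throughout the paper, $M$ is a closed smooth manifold with $H^*(M,\bZ)=\bZ[x]/(x^{n+1})$, oriented by $x^n$. A two-dimensional torus $T$ acts smoothly on $M$ with finite kernel. We put $\Lambda={\rm Hom}(T,S^1)=H^2(BT,\bZ)$, and we write $t^m$ for the character corresponding to $m\in\Lambda$. Let $\mathfrak t$ be the dual of the plane $\Lambda_\bR=\Lambda\otimes\bR$.

\subsection{\normalsize The fixed point data}

The facts in this subsection are essentially classical (cf. [{\bf Br}, Chapter VII], [{\bf P1}]). Let $L$ be the line bundle with $c_1(L)=x$. The action lifts to $L$ by [{\bf HY}], and from now on $x$ also denotes the equivariant first Chern class. The unit circle bundle $S(L)$ is an integral homology sphere on which $T\times S^1$ acts.

Let $H\subset T$ be a subtorus (resp. the product of a subtorus and a $p$-group), and let $\alpha$ be a character of $H$. The part of $M^H$ over which $H$ acts on $L$ by $\alpha$ is $S(L)^{H'}/S^1$, where $H'=\{(h,\alpha(h)^{-1})\}$. If it is nonempty, Smith theory and the Gysin sequence show that it is connected, and that its integral (resp. mod $p$) cohomology is a truncated polynomial ring on $x$.

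Taking $H=T$, we see that the components $F_a$ of $M^T$ are indexed by a finite set $A\subset\Lambda$, with
$$x|_{F_a}=a+x_a,\qquad H^*(F_a,\bZ)=\bZ[x_a]/(x_a^{n_a}).$$
We set $n_a=0$ for $a\notin A$. By counting Euler characteristics, the component $M'$ belonging to $(H,\alpha)$ satisfies
\begin{equation}\label{smith}
\tfrac12\dim M'=\sum_{a|_H=\alpha}n_a-1.
\end{equation}
In particular $\sum_a n_a=n+1$. Since no subcircle acts trivially, $A$ is not contained in a line.

Let $N_a$ be the normal bundle of $F_a$. The integral over $M$ of $(x-a)^i\prod_{b\neq a}(x-b)^{n_b}$ is $0$ for $i<n_a-1$ and $1$ for $i=n_a-1$. The localization formula [{\bf AB}] therefore gives
\begin{equation}\label{euler}
e_T(N_a)=\pm\prod_{b\neq a}(x-b)^{n_b}\big|_{F_a}.
\end{equation}

\begin{defn}
For $m\in\Lambda\setminus\{0\}$, let $\nu_a(m)$ be the multiplicity of $t^m$ in a fiber of $N_a\otimes\bC$. The {\em defect} at $a\in A$ is the even function
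$$c_a(m)=n_{a+m}+n_{a-m}-\nu_a(m).$$
We put $e_a(m)=\sum_{k\geq1}c_a(km)$.
\end{defn}

For a linear action on $\CP^n$ all defects vanish. We say that $a,b\in A$ are {\em matched modulo} $m$ if
\begin{equation}\label{match}
\sum_{k\in\bZ}c_a(m'+km)=\sum_{k\in\bZ}c_b(m'+km)\qquad\text{for all }m'\in\Lambda\setminus\bR m .
\end{equation}

\begin{prop}\label{weights}
i) If $v\in\Lambda$ is primitive and $k$ is $1$ or a prime power, then $e_a(kv)=0$.

ii) We have $e_a(m)\geq0$. If $e_a(m)=0$ and $b\in A\cap(a+\bZ m)$, then $e_b(m)=0$, and $a,b$ are matched modulo $m$.

iii) If $\nu_a(m)>0$, then $a$ is matched modulo $m$ with some $b\neq a$ in $A\cap(a+\bZ m)$.
\end{prop}

\pf Write $m=kv$ with $v$ primitive, so that $H=\ker t^m\simeq S^1\times\bZ_k$. Let $M'$ be the component of $M^H$ containing $F_a$. Put $A'=A\cap(a+\bZ m)$ and $J=\{b: F_b\subset M'\}\subset A'$. By the definition of $c_a$,
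$$\tfrac12\dim M'=\sum_{b\in A'}n_b-1-e_a(m).$$
So i) follows from (\ref{smith}).

Let $H_2\subset H$ be the product of $S^1$ and the $2$-part of $\bZ_k$. The components of $M^{H_2}$ have $H^1(\,\cdot\,,\bZ_2)=0$, and $M'$ is a fixed component of a group of odd order acting on one of them. Hence $M'$ is orientable. By localization,
$$\int_{M'}(x-a)^{n_a-1}\prod_{b\in J\setminus\{a\}}(x-b)^{n_b}\neq0 .$$
Thus $\frac12\dim M'\leq\sum_{b\in J}n_b-1$, that is, $e_a(m)\geq\sum_{b\in A'\setminus J}n_b$.

For $b\in J$, the tangential representations of $H$ at $F_a$ and $F_b$ agree, and $b-a\in\bZ m$. This gives (\ref{match}) and $e_b(m)=e_a(m)$. If $e_a(m)=0$, then $J=A'$, which proves ii). If $\nu_a(m)>0$, then $\dim M'>\dim F_a$, so $J\neq\{a\}$, which proves iii). \qed

By i) with $k=1$, the weights of $N_a$ have exactly the same directions as the differences $b-a$, $b\in A\setminus\{a\}$.

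\subsection{\normalsize A vanishing theorem}

Put $\sh(y)=e^{y/2}-e^{-y/2}$. In the completed rational equivariant cohomology of $M$, consider the ratio of the $\widehat A$-class of $M$ to that of the linear model,
\begin{equation}\label{psi}
\psi(M)=\widehat A_T(M)\prod_{b\in A}\left(\frac{\sh(x-b)}{x-b}\right)^{n_b}.
\end{equation}
Let $y$ run over the equivariant Chern roots of $N_a$, and identify $e^m$ with $t^m$. By (\ref{euler}), the restriction of $\psi(M)$ to $F_a$ is
\begin{equation}\label{psia}
\psi_a=\pm\,\phi_a\,\frac{\prod_{b\neq a}\sh(x-b)^{n_b}}{\prod_y\sh(y)},\qquad
\phi_a=\widehat A(F_a)\left(\frac{\sh(x_a)}{x_a}\right)^{n_a}.
\end{equation}
Its restriction to a point of $F_a$ is Petrie's function
\begin{equation}\label{bar}
\overline\psi_a=\pm\prod_{m\in(\Lambda\setminus\{0\})/\pm}\sh(m)^{c_a(m)}.
\end{equation}

Let $\mathcal S=\bQ[\frac12\Lambda]$ and $\mathcal R=\mathcal S[\lambda,\lambda^{-1}]$. For $\xi=(k,m)$ we write $e^\xi=\lambda^kt^m$, and for $u=(y,z)\in\bR\times\mathfrak t$ we write $\xi(u)=ky+m(z)$. Set
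$$\chi_a=(1,-a),\qquad R=\prod_a\sh(\chi_a)^{n_a},\qquad Z_a=\{u:\chi_a(u)=0\},\qquad Z=\bigcup_aZ_a .$$
For $\kappa\in\frac12\bZ$, define
$$\res_a:\lambda^\kappa\mathcal R\to H^*(F_a,\bQ)\otimes\mathcal S,\qquad \lambda^kt^m\mapsto e^{kx_a}t^{ka+m}.$$
The kernel of $\res_a$ consists of the multiples of $(e^{\chi_a}-1)^{n_a}$. These polynomials are pairwise coprime.

We need two functions of $u=(y,z)$:
$$h_R(u)=\frac12\sum_an_a|\chi_a(u)|,\qquad
h(u)=\frac14\sum_{m}\nu_a(m)|m(z)|\quad\text{for }u\in Z_a .$$
The first is the support function of the Newton polytope of $R$. The second is a norm on each plane $Z_a$. If $0\neq u\in Z_a\cap Z_b$ with $a\neq b$, then $z$ generates a circle, and $F_a$, $F_b$ lie in the same component of its fixed point set. So the two definitions of $h(u)$ agree, and $h$ is continuous on $Z$.

\begin{thm}\label{vanish}
There is $\Psi\in\mathcal R$ such that $\res_a\Psi=\psi_a$ for all $a\in A$, and whose Newton polytope $\Delta$ satisfies $\Delta=-\Delta$ and
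\begin{equation}\label{tight}
\max_{\xi\in\Delta}\xi(u)=h_R(u)-h(u)\qquad\text{for all }u\in Z .
\end{equation}
\end{thm}

By (\ref{bar}), the restriction of $h_R-h$ to $Z_a$ is the support function of the Newton polygon of $\overline\psi_a=\Psi(t^a,t)$. So (\ref{tight}) says that this polygon is the full image of $\Delta$ under $(k,m)\mapsto ka+m$. In other words, every coefficient of $\Psi$ that would project outside it vanishes.

\subsection{\normalsize Proof of Theorem \ref{vanish}}

We proceed in three steps.

1) {\em A polynomial with the given restrictions.} By Wu's formula, $w_2(M)=(n+1)x \bmod 2$. For $k\in\frac{n+1}2+\bZ$, let $\mathcal D_k$ be the Spin$^c$ Dirac operator with determinant line bundle $L^{2k}$. The action lifts to the Spin$^c$ structure after composing with the squaring map of $T$, so $\Ind(\mathcal D_k)\in\mathcal S$. The fixed point formula [{\bf AS}] and (\ref{euler}) give
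\begin{equation}\label{index}
\Ind(\mathcal D_k)=\int_Me^{kx}\widehat A_T(M)=\sum_a\mathop{\rm Res}_{x=a}\frac{e^{kx}\psi_a\,dx}{\prod_b\sh(x-b)^{n_b}} .
\end{equation}
Put $\lambda=e^x$, and take $k=i-\frac{n-1}2$ with $0\leq i\leq n$. The right side becomes the sum of the residues of $\lambda^i\psi_a\,d\lambda/\widetilde R$. Here $\widetilde R=\lambda^{(n+1)/2}R$ is a polynomial of degree $n+1$ in $\lambda$, whose leading coefficient is a unit of $\mathcal S$.

The sum of the residues of $\lambda^{i+j}d\lambda/\widetilde R$ belongs to $\mathcal S$. It is zero for $i+j<n$ and a unit for $i+j=n$. Hence there is $\Psi_0\in\mathcal S[\lambda]$ such that
$$\sum_a\mathop{\rm Res}_{\lambda=t^a}\frac{\lambda^i(\Psi_0-\psi_a)\,d\lambda}{\widetilde R}=0,\qquad 0\leq i\leq n .$$
Testing against the polynomials $(\lambda-t^a)^i\prod_{b\neq a}(\lambda-t^b)^{n_b}$, $0\leq i<n_a$, we get $\res_a\Psi_0=\psi_a$ for all $a$.

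2) {\em Crossing a wall.} Let $C$ be a chamber, that is, a component of the complement of $Z$ in $\bR\times\mathfrak t$. Expand each $1/\sh(\chi_a)$ in powers of whichever of $e^{\pm\chi_a}$ has negative exponent on $C$. We obtain a series
$$\Psi_0/R=\sum_\xi\theta_C(\xi)e^\xi .$$
For each $u\in\overline C$, the numbers $\xi(u)$ are bounded above on its support.

Let $u\in Z_a$ lie on no other $Z_b$, and let $C,C'$ be the two chambers adjacent to $u$. We claim that
\begin{equation}\label{wall}
\theta_C(\xi)=\theta_{C'}(\xi)\qquad\text{if }\ \xi(u)+h(u)>0 .
\end{equation}
Give $e^\xi$ the degree $\xi(u)$, and expand $G=\Psi_0/\prod_{b\neq a}\sh(\chi_b)^{n_b}$ in descending degrees. This expansion is the same for $C$ and $C'$, and each homogeneous part $G_\gamma$ is a Laurent polynomial. The map $\res_a$ preserves degrees. By (\ref{psia}), $\res_aG=\pm\phi_a/\prod_y\sh(y)$, and this series starts in degree $-h(u)$. So for $\gamma>-h(u)$ we have $\res_aG_\gamma=0$, and $G_\gamma$ is divisible by $\sh(\chi_a)^{n_a}$. The two expansions of the quotient then coincide. Since $\sh(\chi_a)$ has degree zero, (\ref{wall}) follows.

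3) {\em Connectedness.} Fix $\xi$, and consider the open subset
$$\Omega_\xi=\{u\in Z:\xi(u)+h(u)>0\}$$
of $Z$. Since $h$ is a norm on $Z_a$, the complement of $\Omega_\xi$ in $Z_a$ is a closed convex cone containing no line. As $\dim Z_a=2$, the set $\Omega_\xi\cap Z_a$ is connected. It also meets each line $Z_a\cap Z_b$. Hence $\Omega_\xi$ is connected.

Let $u\in\Omega_\xi$. Any two chambers whose closures contain $u$ are joined by crossing walls at points arbitrarily close to $u$. By (\ref{wall}), they give the same value of $\theta_C(\xi)$. This value is locally constant in $u$, so it is a constant $\theta(\xi)$.

Choose linearly independent $u_1,u_2,u_3\in Z$, and a chamber adjacent to each $\pm u_i$. If $\xi(\pm u_i)\geq0$, then $\pm u_i\in\Omega_\xi$. Thus $\theta(\xi)\neq0$ implies a bound on each $|\xi(u_i)|$, and $\theta$ has finite support. Set
$$\Psi=\Psi_0-R\sum_\xi\theta(\xi)e^\xi\in\mathcal R .$$
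For $u\in Z\cap\overline C$, the expansion of $\Psi/R$ in $C$ contains only exponents with $\xi(u)\leq-h(u)$. Multiplying by $R$ gives the inequality $\leq$ in (\ref{tight}). The reverse inequality holds because $\Psi(t^a,t)=\overline\psi_a$.

Finally, let $*$ denote the involution $e^\xi\mapsto e^{-\xi}$. The class $\psi(M)$ has components only in degrees divisible by $4$. So $\Psi^*$ has the same restrictions as $\Psi$, and $R$ divides $\Psi-\Psi^*$. A nonzero multiple of $R$ has width at least $2h_R(u)$ in the direction $u$. By (\ref{tight}), $\Psi=\Psi^*$. \qed

\subsection{\normalsize The faces of the Newton polytope}

From now on, a {\em line} is an affine line in $\Lambda_\bR$ which meets $A$ and is parallel to the difference of two points of $A$. The {\em points} of a line $\ell$ are the elements of $A\cap\ell$. If $v$ is a primitive vector parallel to $\ell$, the function $k\mapsto c_a(kv)$ on the positive integers is called the {\em defect of $a$ along $\ell$}.

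Suppose that $\ell$ has at least two points. The components $F_a$, $a\in\ell$, are the $T$-fixed components of one component $M_\ell$ of the fixed point set of the circle $\ker t^v$. This manifold is again an integral cohomology projective space. We write $\psi_{a,\ell}$ for the restriction of $\psi(M_\ell)$ to $F_a$. Formulas (\ref{euler}), (\ref{psia}) and (\ref{bar}) hold for $M_\ell$, with only the points of $\ell$ and the weights parallel to $v$ appearing.

Choose $z\neq0$ with $v(z)=0$, and let $u=(a(z),z)$ for $a\in\ell$. Let $\Delta_\ell$ be the face of $\Delta$ on which $u$ is maximal. Changing the sign of $z$ replaces $\Delta_\ell$ by $-\Delta_\ell$.

\begin{prop}\label{face}
A translate of $\Delta_\ell$ is the Newton polygon of a Laurent polynomial $\Psi_\ell$ such that $\Psi_\ell^*=\Psi_\ell$ and $\res_a\Psi_\ell=\psi_{a,\ell}$ for all points $a$ of $\ell$. The image of $\Delta_\ell$ under $(k,m)\mapsto ka+m$ is a translate of the segment $[0,\delta_av]$, where
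\begin{equation}\label{delta}
\delta_a=\sum_{k\geq1}k\,c_a(kv).
\end{equation}
\end{prop}

\pf Give the normal bundle $N$ of $M_\ell$ the complex structure whose weights are positive on $z$. For $b\notin\ell$, let $\epsilon_b$ be the sign of $(a-b)(z)$. Then
$$\psi_a=\psi_{a,\ell}\,\frac{\prod_{b\notin\ell}\sh(\epsilon_b(x-b))^{n_b}}{\prod_y\sh(y)},$$
where $y$ now runs over the Chern roots of $N$. The leading term of the fraction in the direction $z$ is the restriction of $e^\eta$, with
$$\eta=\tfrac12\Big(\sum_{b\notin\ell}\epsilon_bn_b(x-b)-c_1^T(N)\Big)\in\tfrac12H^2_T(M_\ell,\bZ)=\tfrac12(\bZ x\oplus\Lambda).$$
Let $\Psi_\ell$ be $e^{-\eta}$ times the part of $\Psi$ supported on $\Delta_\ell$, where $e^x=\lambda$. By (\ref{tight}), $\res_a\Psi_\ell=\psi_{a,\ell}$. The image of $\Delta_\ell$ is the corresponding face of the Newton polygon of $\overline\psi_a$, and this gives (\ref{delta}).

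Both $\Psi_\ell$ and $\Psi_\ell^*$ lie in $\lambda^\kappa\mathcal R$ for the same $\kappa\in\frac12\bZ$, and they have the same restrictions. So their difference is divisible by $\prod_{b\in\ell}\sh(\chi_b)^{n_b}$. Under $(k,m)\mapsto ka+m$, the Newton polygons of $\Psi_\ell$ and $\Psi_\ell^*$ both map onto $[-\delta_av/2,\delta_av/2]$. The image of the Newton polygon of that product is strictly longer, since $N_a$ has weights parallel to $v$. Hence the difference is zero. \qed

\begin{defn}
A line $\ell$ is {\em rigid} if it has only one point, or if the first coordinate $k$ is constant on $\Delta_\ell$.
\end{defn}

In the second case, $\Psi_\ell^*=\Psi_\ell$ shows that $\Psi_\ell$ is independent of $\lambda$. By (\ref{bar}), all points of a rigid line have the same defect along it. We call this the {\em defect of the line}.

\subsection{\normalsize The defect along a line}

Let $g$ be a finitely supported integer valued function on the positive integers, and put $e_g(d)=\sum_{k\geq1}g(kd)$. We call $g$ {\em balanced} if $e_g(d)=0$ whenever $d$ is $1$ or a prime power. A {\em term} of $g$ is an integer $m$ with $g(m)\neq0$. The term is {\em positive} or {\em negative} according to the sign of $g(m)$.

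By Proposition \ref{weights}, defects along a line are balanced, and hence so are their differences. A balanced function satisfies
\begin{equation}\label{count}
\sum_mg(m)=0,\qquad\sum_mg(m)\log m=0 .
\end{equation}

\begin{lemma}\label{bal}
Let $g$ be balanced.

i) If $g\neq0$, it has at least two positive terms and at least two negative terms.

ii) Let $\tau>0$. Assume that $g(m)\leq0$ for $m<\tau$, that $g(m)=0$ for $m>5\tau$, and that $e_g(d)\geq0$ for $d>\tau$. Then $g=0$.

iii) If $k$ divides all positive terms of $g$, then $e_g(k)=0$.
\end{lemma}

\pf Counted with multiplicity, the positive and negative terms are equal in number, and each prime power divides equally many of each. So a prime power dividing all terms of one sign divides all terms. This proves iii). If there were only one term of some sign, all terms would be divisible by exactly the same prime powers, and so would be equal. This proves i).

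For ii), let $\mu$ be the M\"obius function. We use the weight familiar from Selberg's sieve,
$$\omega(d)=\sum_{j|d}\mu(j)\log^+\frac{d}{j\tau}.$$
It vanishes for $d\leq\tau$. If $\rho=d/\tau\in(1,5]$, then
$$\omega(d)\geq\log\rho-\log^+(\rho/2)-\log^+(\rho/3)>0 .$$
By M\"obius inversion and (\ref{count}),
$$\sum_de_g(d)\omega(d)=\sum_mg(m)\log^+\frac m\tau=\sum_mg(m)\log^+\frac\tau m .$$
Every summand on the left is nonnegative, and every summand on the right is nonpositive. So all of them vanish. Thus $g(m)=0$ for $m\neq\tau$, and then $g=0$ by (\ref{count}). \qed

In the next lemma, distances on $\ell$ are measured in multiples of $v$.

\begin{lemma}\label{line}
Let $a$ be a point of $\ell$ with nonzero defect along $\ell$, and let $d$ be the largest term of this defect.

i) Each positive term is the distance from $a$ to another point of $\ell$. The term $d$ is positive, every negative term properly divides a positive term, and there is a positive term smaller than $d/5$.

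ii) The defect of any point of $\ell$ at distance $d$ from $a$ has a term $\geq d$.

iii) The line $\ell$ has at least four points.

iv) If $\ell$ is rigid and $d_1>d_2$ are positive terms, then $A\cap\ell$ has diameter at least $d_1+d_2$.
\end{lemma}

\pf The first assertion of i) holds by the definition of $c_a$. The next two follow from $e_a\geq0$, and the last from Lemma \ref{bal} ii) with $\tau=d/5$. Part ii) follows from Proposition \ref{weights} ii), since $e_a(dv)>0$. For iii), choose $a$ with $d$ maximal. We get two points at distance $d$, each having another point within distance less than $d/5$.

For iv), identify the points with integers, the smallest being $0$. Every point has a partner at distance $d_1$ and a partner at distance $d_2$. If the diameter is less than $d_1+d_2$, all partners of a given point lie on the same side of it. Suppose that the partners of a point $s$ are on its right, as is the case for $s=0$. Then those of $s+d_1$ are on its left, so $s+d_1-d_2$ is a point whose partners are on its right. Iterating gives infinitely many points, which is absurd. \qed

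\section{\normalsize Rigidity of the Pontryagin classes}

The main results are stated in Section 2.1. In Section 2.2 we choose an extremal pair of parallel lines and state two intermediate results about it. In Section 2.3 we derive the main theorem from them.

\subsection{\normalsize The rigidity theorem}

\begin{thm}\label{main}
Let $M$ be a closed smooth manifold with $H^*(M,\bZ)=\bZ[x]/(x^{n+1})$, on which a two-dimensional torus $T$ acts smoothly with finite kernel. Then the defect $c=c_a$ is independent of $a\in A$, and
\begin{equation}\label{pont}
p_T(M)=\prod_{a\in A}\big(1+(x-a)^2\big)^{n_a}\prod_{m\in(\Lambda\setminus\{0\})/\pm}(1+m^2)^{-c(m)} .
\end{equation}
Moreover, there is $f\in\mathcal S$ with $f(1)=1$ such that, for all $k\in\frac{n+1}2+\bZ$,
\begin{equation}\label{ind}
\Ind(\mathcal D_k)=f\cdot\Ind(\mathcal D_k^0).
\end{equation}
Here $\mathcal D^0_k$ is the corresponding operator for the linear action on $\CP^n$ with the same data $(a,n_a)$.
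\end{thm}

Forgetting the action in (\ref{pont}), we obtain Petrie's conjecture in rank at least two.

\begin{cor}\label{cor1}
If a compact Lie group of rank at least two acts smoothly and effectively on a closed manifold $M$ with $H^*(M,\bZ)=\bZ[x]/(x^{n+1})$, then $p(M)=(1+x^2)^{n+1}$.
\end{cor}

For $n\geq3$, simply connected surgery shows that the Pontryagin classes determine a homotopy $\CP^n$ up to finitely many diffeomorphism types (cf. [{\bf De}, \S 1]). A compact Lie group of rank at most one has dimension at most three. This gives the following consequence.

\begin{cor}
If a homotopy $\CP^n$ has nonstandard Pontryagin classes, every compact Lie group acting on it smoothly and effectively has dimension at most three. For each $n\geq3$, only finitely many homotopy $\CP^n$'s admit an effective smooth $T^2$-action.
\end{cor}

\subsection{\normalsize Two intermediate results}

Call two distinct parallel lines {\em compatible} if both are rigid and they have the same defect. We will prove that any two distinct parallel lines are compatible. Assume that this is false.

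Choose linear coordinates $(X,Y)$ on $\Lambda_\bR$ such that $X$ is injective on $A$. Then every line is the graph of an affine function of $X$. Among the finitely many incompatible pairs, choose a pair $\ell_0,\ell_1$ whose vertical distance is smallest. Shears $Y\mapsto Y+\sigma X$ preserve vertical distances. After a shear, a change of the lift of the action to $L$, and a rescaling of the coordinates, we may assume that
$$\ell_0=\{Y=0\},\qquad\ell_1=\{Y=1\},$$
and that their primitive direction is $v=(1,0)$. Minimality has two consequences.

\medskip
(M1) {\em A non-rigid line has vertical distance at least $1$ from every point of $A$ not on it.}

\medskip
(M2) {\em If $a,b\in A$, if $m$ is not parallel to $b-a$, and if $c_a(m)\neq c_b(m)$, then $|X(m)|\leq|\det(b-a,m)|$.}

\medskip
\noindent For (M2), note that the lines through $a$ and $b$ in the direction $m$ are incompatible, and that their vertical distance is $|\det(b-a,m)|/|X(m)|$.

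Let $P$ and $Q$ be the sets of points of $\ell_0$ and $\ell_1$. We identify these points with their $X$-coordinates, which are all distinct. For $a\in P\cup Q$ and a positive integer $m$, we write $c_a(m)$ for $c_a(mv)$. The roles of $\ell_0$ and $\ell_1$ can be exchanged, and $X$ can be replaced by $-X$.

The first result says that the short terms agree on the two lines.

\begin{thm}\label{short}
Let $a\in P$, $b\in Q$ and $r=|a-b|$. Assume that $P$ has another point at distance less than $r$ from $a$, or that $Q$ has another point at distance less than $r$ from $b$. Then $c_a(m)=c_b(m)$ for $0<m<r/2$.
\end{thm}

The second restricts the position of $Q$ relative to a non-rigid line.

\begin{thm}\label{pivot}
Assume that $\ell_0$ is not rigid. Then there are a nonempty finite set $O\subset\bR$ and numbers $\delta\geq0$, $w_o>0$ such that
\begin{equation}\label{convex}
\delta_a=\delta+\sum_{o\in O}w_o|a-o|\qquad\text{for all }a\in P .
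\end{equation}
For each $o\in O$, at most one pair $(a,b)\in P\times Q$ satisfies $o\leq a<b$, and at most one satisfies $b<a\leq o$.
\end{thm}

Theorem \ref{short} is proved in Section 3, and Theorem \ref{pivot} in Section 4.

\subsection{\normalsize Proof of Theorem \ref{main}}

Let $D_0$ and $D_1$ be the diameters of $P$ and $Q$. Write $P=\{a_1<\dots<a_j\}$ and $Q=\{b_1<\dots<b_k\}$.

By (\ref{convex}), a non-rigid line has a point with nonzero defect. It therefore has at least four points. If $\ell_0$ is not rigid and $k\geq3$, Theorem \ref{pivot} gives the following picture.

\medskip
(S) {\em Every $a\in P$ is either a {\em left point}, meaning $a<b_2$, or a {\em right point}, meaning $a>b_{k-1}$. At most one left point exceeds $b_1$, and at most one right point is less than $b_k$. The function $a\mapsto\delta_a$ is strictly decreasing on the left points and strictly increasing on the right points.}

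\medskip
\noindent Indeed, for any $o\in O$, the inequality $a\leq o$ forces $a<b_2$, and $a\geq o$ forces $a>b_{k-1}$. So the left points lie to the left of all of $O$, and the right points to the right of all of $O$. The statement follows.

Up to exchanging the two lines, there are four cases. We obtain a contradiction in each.

\medskip
{\em Case 1: $\ell_1$ is rigid with zero defect.} Some point of $P$ has nonzero defect. Let $d$ be the largest term occurring on $P$. By Lemma \ref{line}, there are two points of $P$ at distance $d$, both with largest term $d$. Fix $b\in Q$. One of the two points, say $a$, satisfies $r=|a-b|\geq d/2$. It has a positive term $m<d/5<r/2$, and hence a neighbor at distance $m$. Theorem \ref{short} gives $c_a(m)=c_b(m)=0$, a contradiction.

\medskip
{\em Case 2: both lines are rigid, with nonzero defects $g_0\neq g_1$.} Choose $a\in P$, $b\in Q$ with $r=|a-b|$ maximal, and put $\tau=r/2$. Then $D_0+D_1\leq4\tau$, and we may assume that $D_1\leq2\tau$. The point $a$ has a neighbor at distance less than $D_0/5<r$. By Theorem \ref{short}, all terms of $g=g_0-g_1$ are $\geq\tau$.

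By Lemma \ref{line} i) and iv), all terms of $g_1$ are less than $D_1$. So $g_1$ has no negative term $\geq\tau$, and it has at most one positive term $\geq\tau$. If it has none, Lemma \ref{bal} ii) applies to $g$, since the terms of $g_0$ are at most $4\tau$. This gives $g=0$, which is false.

So $g_1$ has exactly one term $\geq\tau$. Then $D_1>\tau$ and $D_0<3\tau$. By Lemma \ref{bal} i), $g$ has two negative terms, and one of them must be a negative term of $g_0$. Hence the largest term of $g_0$ is at least $2\tau$. Also, $g$ has two positive terms, and both are positive terms of $g_0$. Lemma \ref{line} iv) now gives $D_0\geq3\tau$, a contradiction.

\medskip
{\em Case 3: $\ell_0$ is not rigid, and $\ell_1$ is rigid with nonzero defect $g_1$.} Let $d$ be the largest term of $g_1$, and let $m_0<d/5$ be a positive term. The nearest neighbor of $b_k$ is at distance less than $d/5$. So the point of $Q$ at distance $d$ from $b_{k-1}$ lies to its left. By this and the symmetric argument,
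\begin{equation}\label{dbound}
d\leq b_{k-1}-b_1,\qquad d\leq b_k-b_2 .
\end{equation}
After a reflection we may assume that $b_k-a_1\geq a_j-b_1$. Then $b_k-a_1\geq(D_0+D_1)/2$. By (S), some point of $P$ lies outside $[b_1,b_k]$. Hence $b_k-a_1>D_1$, that is, $a_1<b_1$.

We claim that $c_a=g_1$ for every $a\in P$ satisfying
\begin{equation}\label{outer}
a<b_1,\qquad r:=b_k-a\geq D_0/2,\qquad a-a_1<r/2 .
\end{equation}
Note that $r>D_1\geq d$, and that all terms of $c_a$ are at most $2r$. By Theorem \ref{short}, $g=c_a-g_1$ vanishes below $r/2$. If $d<r/2$, Lemma \ref{bal} ii) with $\tau=r/2$ gives $g=0$.

Suppose that $d\geq r/2$. We show that no point of $P$ has distance from $a$ in the interval $[r/2,d]$. The points to the left of $a$ are at distance less than $r/2$, by (\ref{outer}). By (\ref{dbound}), a left point to the right of $a$ is at distance less than
$$b_2-a\leq r-d\leq r/2 ,$$
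and a right point is at distance greater than $b_{k-1}-b_1\geq d$. Thus $c_a\leq0$ on $[r/2,d]$. The negative terms of $g_1$ are at most $d/2<r/2$. So $g(m)\leq0$ for $m<d$. Since $2r\leq4d$, Lemma \ref{bal} ii) with $\tau=d$ gives $g=0$. This proves the claim.

The claim applies to $a_1$. Therefore $a'=a_1+m_0$ and $a_1+d$ belong to $P$. They are left points, because the right points are at distance greater than $d$ from $a_1$. At most one left point exceeds $b_1$, so $a'<b_1$. As $m_0<D_1/5$, the point $a'$ also satisfies (\ref{outer}). Hence $c_{a'}=g_1=c_{a_1}$, and $\delta_{a'}=\delta_{a_1}$. This contradicts (S).

\medskip
{\em Case 4: neither line is rigid.} We may assume that $D_0\geq D_1$. Statement (S) holds for both lines. Hence the intervals $[a_2,a_{j-1}]$ and $[b_2,b_{k-1}]$ are disjoint. After a reflection, $a_{j-1}<b_2$. Then $b_2,\dots,b_k$ are right points of $\ell_1$, so
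\begin{equation}\label{incr}
\delta_{b_2}<\delta_{b_3}<\dots<\delta_{b_k}.
\end{equation}
We also have $a_j<b_2$. Otherwise (S) for $\ell_0$ would give $a_j>b_{k-1}$, and since $k\geq4$, the two right points $b_2,b_3$ would both be less than $a_j$.

Thus $b_i-a_1>D_0\geq D_1$ for $i\geq2$. Apply Theorem \ref{short} to the pairs $(a_1,b_i)$. It shows that $c_{b_2},\dots,c_{b_k}$ agree on all $m\leq D_1/2$. Call the remaining terms {\em long}. By Lemma \ref{line} i), long terms are positive. By (\ref{count}), the number and the product of the long terms, counted with multiplicity, are the same at $b_2,\dots,b_k$.

Let $b_i$ be the largest point of $Q$ with $b_i\leq(b_1+b_k)/2$. Every long term at $b_k$ is at least $b_k-b_i$. If $i\geq2$, put $b=b_i$; every long term at $b$ is at most $b_k-b_i$. If $i=1$, put $b=b_2$; every long term at $b$ equals $b_2-b_1$, which is again at most $b_k-b_i$. Since the numbers and products agree, $b$ and $b_k$ have the same long terms. Hence $c_b=c_{b_k}$, which contradicts (\ref{incr}).

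\medskip
We have shown that any two distinct parallel lines are compatible. Since $A$ is not contained in a line, every line is rigid, and $c_a$ is independent of $a$.

Let $\ell$ be a line through $a$ with at least two points. By Proposition \ref{face}, $\psi_{a,\ell}=\Psi_\ell$ lies in $\mathcal S$, so it does not involve $x_a$. By (\ref{psia}) for $M_\ell$, its leading coefficient in $t^v$, where $v$ is the primitive direction of $\ell$, is $\pm\phi_ae^{\kappa x_a}$ for some $\kappa\in\frac12\bZ$. As $\phi_a$ is even in $x_a$ and has constant term $1$, this forces $\phi_a=1$. Using (\ref{psia}) again, we find that $\psi_a=\prod_{\ell\ni a}\psi_{a,\ell}$ does not involve $x_a$. Hence
$$\psi_a=\overline\psi_a=f:=\prod_{m\in(\Lambda\setminus\{0\})/\pm}\left(\frac{\sh(m)}{m}\right)^{c(m)}\in\mathcal S$$
for all $a\in A$.

Restriction to $M^T$ is injective in equivariant cohomology, so $\psi(M)=f$. Now (\ref{index}) gives (\ref{ind}). The $\widehat A$-class determines the rational Pontryagin classes, and $H^*_T(M,\bZ)$ is torsion free. So (\ref{psi}) gives (\ref{pont}). \qed

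{\bf Remark 2.1.} The hypothesis on the rank enters twice. For a circle action, the sets $\Omega_\xi$ of Section 1.3 need not be connected, and there are no parallel lines to compare. The argument therefore does not decide Petrie's conjecture for $S^1$, $SO(3)$ or $SU(2)$.

\section{\normalsize Proof of Theorem \ref{short}}

The idea is to compare $c_a$ and $c_b$ by means of (\ref{match}) along the line joining $a$ and $b$. However, $a$ and $b$ need not be matched modulo $b-a$. In Section 3.1 we prove a lemma on rigid lines which removes this difficulty. We apply it in Section 3.2.

\subsection{\normalsize Transport along a rigid line}

\begin{lemma}\label{transport}
Let $\ell$ be a rigid line with primitive direction $v'$, and let $m\in\Lambda\setminus\bR v'$. For each point $a$ of $\ell$, let $E_a$ be the restriction of $c_a$ to $m+\bZ v'$. Assume that for any two distinct points $a,b$ of $\ell$, the support of $E_a-E_b$ is empty or has diameter less than the distance from $a$ to $b$. Then all the $E_a$ are equal.
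\end{lemma}

\pf Identify the points of $\ell$ with integers, the smallest being $0$ and the largest $D$. Let $g$ be the defect of $\ell$. Call $a,b$ {\em linked} if $E_a=E_b$. If $e_g(|a-b|)=0$, then $a,b$ are matched modulo their difference, by Proposition \ref{weights} ii). The assumption on supports then shows that they are linked. We may therefore assume that $g\neq0$.

First, it is enough to link all points but one. Indeed, let $a$ be the remaining point, and let $\rho$ be its distance to the nearest other point. The function $E_a-E_b$ is the same for all $b\neq a$, and its support has diameter less than $\rho$. By (\ref{count}), the lengths of the weights of $N_a$ parallel to $v'$ have the same geometric mean as the distances from $a$ to the other points $b$, counted with multiplicities $n_b$. So one of these weights has length at least $\rho$. By Proposition \ref{weights} iii), $a$ is matched with another point modulo this weight, and hence is linked to it.

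Let $d$ be the largest term of $g$. Points at distance greater than $d$ are linked. If $D>2d$, this links all points. So assume $D\leq2d$, and put $l=D-d\leq d$. By Lemma \ref{line}, $l>0$, and all positive terms other than $d$ are at most $l$. If $e_g(k)>0$, then $k$ divides a positive term. Thus
\begin{equation}\label{kept}
e_g(k)=0\qquad\text{if }\ k>\max(l,d/2)\ \text{ and }\ k\neq d .
\end{equation}
Every point has a partner at distance $d$. So $l$ and $d$ are points, and no point lies strictly between them. The points less than $l$ are linked to $D$, and the points greater than $d$ are linked to $0$. Hence all points other than $l$ and $d$ are linked. If $l=d$, we are done. Otherwise it suffices to link $l$ to one of those points.

Put $\gamma=d-l>0$, and let $s$ be the largest point less than $l$. Then $s+d$ is a point. We distinguish three cases.

1) Suppose that $s=0$. The points are $0,l,d,D$, and the positive terms are $l$ and $d$. Assume that $l$ does not divide $d$. Then some prime power divides $l$ but not $d$, and another divides $d$ but not $l$. Each negative term divides $l$ or $d$. Since $g$ is balanced, $g(l)$ of the negative terms divide $l$ only, and $g(d)$ of them divide $d$ only. These are all the negative terms, and they are proper divisors. This contradicts (\ref{count}). So $l$ divides $d$. By Lemma \ref{bal} iii), $e_g(l)=0$, and $l$ is linked to $0$.

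2) Suppose that $s>0$ and $l-s<\min(\gamma,d/2)$. Then (\ref{kept}) links $l$ to the point $s+d>d$.

3) Suppose that $s>0$ and $l-s\geq\min(\gamma,d/2)$. The point $l$ has a neighbor at distance less than $d/5$. Hence $\gamma<d/5$ and $l>d/2$. If $e_g(l)=0$, then $l$ is linked to $0$. Otherwise $l$ divides a positive term, and this term must be $l$ itself. Then every point also has a partner at distance $l$.

If $i$ is a point with $0<i<l$, then $i+l$ is a point. It exceeds $l$, so it is at least $d$, and $i+l-d=i-\gamma$ is a point. By descent, $i$ is a multiple of $\gamma$. Next, $s+d-l=s+\gamma$ is a point strictly between $s$ and $d$, so it equals $l$. It follows that all points are multiples of $\gamma$. By Lemma \ref{bal} iii), $e_g(\gamma)=0$, and $l$ is linked to $s$. \qed

\subsection{\normalsize Completion of the proof}

Let $a,b,r$ be as in Theorem \ref{short}. Let $\ell$ be the line through $a$ and $b$, with primitive direction $v'$. Its slope is $\pm1/r$. The extra point in the hypothesis therefore has vertical distance from $\ell$ strictly between $0$ and $1$. By (M1), $\ell$ is rigid.

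Let $0<m<r/2$. Consider two points $a',b'$ of $\ell$ at horizontal distance $r'>0$. For any $m'\in mv+\bZ v'$, we have
$$|\det(b'-a',m')|=\frac{r'}r\,m<\frac{r'}2 .$$
If $c_{a'}(m')\neq c_{b'}(m')$, then (M2) gives $|X(m')|<r'/2$. Any two such vectors $m'$ thus differ horizontally by less than $r'$. So Lemma \ref{transport} applies to the coset $mv+\bZ v'$, and it gives $c_a(mv)=c_b(mv)$. \qed

\section{\normalsize Proof of Theorem \ref{pivot}}

In Section 4.1 we read off the set $O$ from the face $\Delta_{\ell_0}$. In Section 4.2 we turn $\ell_0$ about a point of $O$, and follow it along the edges of $\Delta$ until it reaches another non-rigid line.

\subsection{\normalsize The edges of the face}

For $(y,\sigma)\in\bR^2$, let $\ell(y,\sigma)$ be the affine line $Y=\sigma X+y$. It need not meet $A$. Let $\Delta(y,\sigma)$ be the face of $\Delta$ on which the linear function
$$u_{y,\sigma}:\ (k,m)\mapsto ky+Y(m)-\sigma X(m)$$
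is maximal. A point $a\in A$ lies on $\ell(y,\sigma)$ exactly when $u_{y,\sigma}\in Z_a$. If two points of $A$ lie on $\ell=\ell(y,\sigma)$, then $\Delta(y,\sigma)=\Delta_\ell$, up to the choice of sign made in Section 1.4.

Use $(k,X(m))$ as coordinates on $\Delta(0,0)=\Delta_{\ell_0}$. By Proposition \ref{face}, this polygon is centrally symmetric. So it is a Minkowski sum of segments in distinct directions. At most one of these has constant $k$; let $\delta\geq0$ be its length. Write the others as translates of
$$[\,0,(w_o,-w_oo)\,],\qquad w_o>0,\quad o\in O .$$
The set $O$ is nonempty because $\ell_0$ is not rigid. Projecting by $(k,X)\mapsto ka+X$ gives (\ref{convex}).

Fix $o\in O$. For small $\sigma$ of either sign, $\sigma\neq0$, the face $\Delta(-\sigma o,\sigma)$ is an edge of $\Delta_{\ell_0}$ parallel to $(1,-o)$. The corresponding line $\ell(-\sigma o,\sigma)$ is $\ell_0$ turned about the point $(o,0)$. We treat $\sigma>0$, which gives the assertion on pairs with $o\leq a<b$. The other assertion follows by replacing $X$ with $-X$.

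\subsection{\normalsize Turning the line}

Choose $\kappa\in\frac12+\bZ$ strictly between the $k$-coordinates of the two ends of this edge. Let $h^+(y,\sigma)$ and $h^-(y,\sigma)$ be the maxima of $u_{y,\sigma}$ over the exponents of $\Psi$ with $k>\kappa$ and with $k<\kappa$ respectively. The difference $h^+-h^-$ is continuous and piecewise linear, and it increases in $y$ with slope at least $1$. So it has a unique zero $y=\rho(\sigma)$, depending continuously on $\sigma$.

By construction, $y=\rho(\sigma)$ if and only if $\Delta(y,\sigma)$ contains points on both sides of $k=\kappa$. In particular, $\rho(\sigma)=-\sigma o$ for small $\sigma>0$. Put $\ell^\sigma=\ell(\rho(\sigma),\sigma)$. This family of affine lines has two properties.

\medskip
1) {\em If $\ell^\sigma$ contains at least two points of $A$, it is not rigid.} This holds because $k$ is not constant on its face.

\medskip
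2) {\em If $\ell^\sigma$ contains exactly one point $a$ of $A$, then $\ell^{\sigma'}$ contains $a$ for all $\sigma'$ near $\sigma$.} Here $u=u_{\rho(\sigma),\sigma}$ lies on $Z_a$ and on no other $Z_b$. The weights of $N_a$ are parallel to the differences $b-a$, so $h_R-h$ is linear on a neighborhood of $u$ in $Z_a$. By (\ref{tight}), all elements of this neighborhood select the same face of $\Delta$. That face has points on both sides of $k=\kappa$, and the assertion follows.

\medskip
Let $\sigma_1\in(0,\infty]$ be the first positive slope for which $\ell^\sigma$ contains two points of $A$. It is well defined, since only finitely many slopes occur between points of $A$. By 2) and continuity, the position of each point of $A$ (above, on, or below $\ell^\sigma$) is constant for $0<\sigma<\sigma_1$.

Now suppose that $a\in P$ and $b\in Q$ satisfy $o\leq a<b$. For small $\sigma>0$, the line $\ell^\sigma$ passes on or above $a$, and below $b$. Its heights $Y_a,Y_b$ over these two points therefore satisfy
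\begin{equation}\label{heights}
0\leq Y_a<Y_b\leq1
\end{equation}
for all $0<\sigma<\sigma_1$. This bounds $\sigma$ by $1/(b-a)$. Hence $\sigma_1$ is finite, and (\ref{heights}) also holds at $\sigma_1$.

By 1), $\ell^{\sigma_1}$ is not rigid. Its vertical distances from $a$ and $b$ are $Y_a$ and $1-Y_b$, and both are less than $1$. By (M1), both are zero. Thus $\ell^{\sigma_1}$ passes through $a$ and $b$. It meets each of $\ell_0$ and $\ell_1$ only once, so there is at most one such pair $(a,b)$.

This proves Theorem \ref{pivot}, and with it Theorem \ref{main}. \qed

\end{document}
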